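\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[letterpaper,margin=1in]{geometry}
\numberwithin{equation}{section}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\disc}{disc}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Activated random walk on a cycle at the critical density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the number of steps $T_n$ that Activated Random Walk on $\Z/n\Z$ takes to fixate. It is expected to be polynomial in $n$ below the critical density $\mu_c$, polynomial with a larger exponent at $\mu_c$, and exponential above $\mu_c$. We address the critical case, for every sleep rate. Any configuration of at most $\mu_cn$ particles fixates in polynomially many steps, whereas $\mu_cn+n^{1/2+\e}$ particles need stretched exponentially many. For a Bernoulli initial configuration of density $\mu_c$ we show that $T_n\ge n^{5/2-o(1)}$, and that $T_n=n^{5/2+o(1)}$ given that there are at most $\mu_cn$ particles. Below $\mu_c$ the exponent is $1$. Above $\mu_c$ we identify the exact exponential rate of $T_n$ and prove an exponential limit law.
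\end{abstract}

\maketitle

\section{Introduction}

Activated Random Walk (ARW) is a system of particles on a graph, each of which is either active or sleepy. Active particles perform independent simple symmetric random walks at rate one. An active particle that is alone at its site falls asleep at rate $\lambda\in(0,\infty)$, and a sleepy particle stays put until another particle arrives and wakes it. Since particles are conserved, ARW is a fixed energy sandpile. It has become a central test case for the theory of self-organized criticality; see the surveys \cite{DRS10,Rol20,LS24}.

On $\Z$ the model has an absorbing state phase transition. There is a critical density $\mu_c=\mu_c(\lambda)\in(0,1)$ such that an ergodic configuration of active particles fixates if its density is below $\mu_c$ and stays active if its density is above $\mu_c$ \cite{RS12,BGH18,RSZ19,HRR23}. The same number governs the driven-dissipative chain on an interval of $m$ sites, where particles are added one at a time and are lost at the two ends. Let $\pi_m$ be the stationary law of this chain, and let $N_m$ be the number of particles in a sample from $\pi_m$. Hoffman, Johnson and Junge \cite{HJJ24} proved that $N_m/m\to\mu_c$, and Forien \cite{For25} gave a second proof.

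On a cycle with fewer particles than sites the process always fixates, and the transition shows in the number of steps this takes. Basu, Ganguly, Hoffman and Richey \cite{BGHR19} proved that this number is $O(n\log^2n)$ when the density is below $\lambda/(1+\lambda)$, and exponential in $n$ when $\lambda$ is small compared to the density. They recorded the general belief that there are three regimes: polynomial below $\mu_c$, polynomial with a different exponent at $\mu_c$, and exponential above $\mu_c$. They left the critical regime as an open problem. It was later shown in \cite{HJJ24} that the time is polynomial at every density below $\mu_c$ and exponential at every density above it; slow phases on higher dimensional tori appear in \cite{FG24,AFG24}. These results need a fixed gap between the density and $\mu_c$. To our knowledge no polynomial upper bound was known at $\mu_c$ itself.

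\subsection{Main Results}

Fix $\lambda\in(0,\infty)$ and start ARW on $\Z/n\Z$ from $K$ active particles. As in \cite{BGHR19}, let $T_n$ be the total number of jumps and attempts to fall asleep before fixation. We write $\P^\mu$ when the sites are initially occupied by independent $\mathrm{Ber}(\mu)$ numbers of particles.

A sequence of events holds \emph{with overwhelming probability} (w.o.p.) if the $n$th event fails with probability at most $\exp(-n^c)$, for some $c>0$ and all large $n$. All constants may depend on $\lambda$ and on fixed parameters such as $\e$. They do not depend on any configuration or number of added particles appearing in a statement. We may thus intersect polynomially many such events.

Our first result gives the critical exponent.

\begin{maintheorem}\label{t:crit}
For every $\e>0$ there is $c>0$ such that, for all large $n$,
\[
\P^{\mu_c}\big(T_n<n^{5/2-\e}\big)\le e^{-n^c}
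\qquad\text{and}\qquad
\P^{\mu_c}\big(T_n>n^{5/2+\e}\,\big|\,K\le\mu_cn\big)\le n^{-c}.
\]
\end{maintheorem}

The conditioning event has probability tending to $1/2$. The next result concerns the fixed energy setting proper, where $K$ is prescribed. It locates the end of the polynomial regime to within $n^{1/2+\e}$ particles, and shows that the critical density lies on the polynomial side.

\begin{maintheorem}\label{t:window}
Start from an arbitrary configuration of $K$ active particles.
\begin{enumerate}[(i)]
\item If $K\le\mu_cn$, then $T_n\le n^{19}$ w.o.p.
\item For every $\e>0$ there is $c>0$ such that if $K\ge\mu_cn+n^{1/2+\e}$, then $T_n\ge e^{n^c}$ w.o.p.
\end{enumerate}
\end{maintheorem}

We have not optimized the exponent $19$. Conditioning on $K=\lfloor\mu_cn\rfloor$ costs only a factor $O(\sqrt n)$ in probability. Hence $\lfloor\mu_cn\rfloor$ particles placed on a uniformly chosen set of sites satisfy $n^{5/2-\e}\le T_n\le n^{19}$ w.o.p. Together with the following theorem, this confirms the three predicted regimes for every sleep rate.

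\begin{maintheorem}\label{t:off}
\begin{enumerate}[(i)]
\item If $0<\mu<\mu_c$ and $\e>0$, then under $\P^\mu$ we have $T_n\le n^{1+\e}$ w.o.p.
\item If $\mu_c<\mu<1$, then the limit
\[
I(\mu)=-\lim_{m\to\infty}\frac1m\log\P(N_m\ge\mu m)
\]
exists in $(0,\infty)$. For any sequence of active initial configurations with $K/n\to\mu$, there are constants $t_n=e^{(I(\mu)+o(1))n}$ such that $T_n/t_n$ converges in law to an exponential variable of mean one. In particular $n^{-1}\log T_n\to I(\mu)$ in $\P^\mu$-probability.
\end{enumerate}
\end{maintheorem}

The main input is a fluctuation bound for $\pi_m$. We identify configurations with their particle counts, and for a configuration $\eta$ on $[1,m]=\{1,\dots,m\}$ we set
\[
\disc(\eta)=\max_{k\le m}\Big|\sum_{y=1}^k(\eta(y)-\mu_c)\Big|.
\]

\begin{maintheorem}\label{t:fluct}
Let $\xi\sim\pi_m$ and $\e>0$. Then $\disc(\xi)\le m^{1/2+\e}$ w.o.p.
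\end{maintheorem}

The earlier bounds \cite{HJJ24,For25,JJM26} control deviations that are a fixed fraction of the length. Johnson, Junge and Meisel \cite{JJM26} define the fluctuation exponent of $N_m$ and single out any bound below $1$ as a goal; Theorem \ref{t:fluct} bounds it by $1/2$.

Our results leave one range undecided. If $0<K-\mu_cn<n^{1/2+\e}$, we prove no polynomial upper bound. Remark \ref{r:open} relates this range to the hyperuniformity conjecture.

We use several ideas from earlier work. Walking surplus particles out of an interval is the device behind the exact sampling theorem of Levine and Liang \cite{LL24}. Stable odometers are used as in \cite{HJJ24}, and the union bound over the numbers of particles entering a subinterval comes from \cite{JJM26}. Lemma \ref{l:free} is related to the principle of \cite{HJJM25} that a stabilization which visits every site produces $\pi_m$. The martingale method and the treatment of the mean are modelled on the work of Kesten \cite{Kes93} and Alexander \cite{Ale97} in first passage percolation, and the exponential law follows the scheme of Aldous \cite{Ald82}. The main new ingredients are the coupling which bounds the martingale increments, and the lower bounds in Lemma \ref{l:tail}, which reach the critical density.

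\subsection{Sketch of the proofs}

\subsubsection{Sketch of the proof of Theorem \ref{t:fluct}}
The stabilized configuration is very sensitive to the instructions, because changing one of them can start an avalanche across the whole interval. We therefore compare laws instead of realizations. Cut the interval into blocks and reveal them from left to right. Let $\Phi$ be the largest number of particles that can be fed in at the right end without pushing more than a prescribed number out at the left end. Resampling a block changes the flow through it only slightly. We make up for this change by sending extra walkers through the unrevealed blocks, which leaves the law of their instructions intact. This bounds the increments of the Doob martingale of $\Phi$ by the fluctuations of a single block. Iterating brings the exponent from $1$ down to $1/2$.

\subsubsection{Sketch of the proofs of Theorems \ref{t:crit}--\ref{t:off}}
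Removing one site turns the cycle into an interval of length $m=n-1$. The jumps out of the removed site drive this interval, and the cycle fixates once the interval retains essentially all $K$ particles. Thus $T_n$ equals $1/\P(N_m\ge K)$ up to polynomial factors.

If the initial discrepancy is of order $\sqrt n$, then $n^{3/2+o(1)}$ jumps per site suffice to produce a fresh sample from $\pi_m$. Each attempt to fixate therefore costs $n^{5/2+o(1)}$ steps. To see that few attempts are needed, we stabilize a longer interval. One of its blocks must have nearly critical density, and that block has essentially only $n^{o(1)}$ distinct boundary conditions available. For the lower bound, a surplus of order $\sqrt n$ in the initial configuration must be transported over a distance $n^{1-o(1)}$, which takes $n^{5/2-o(1)}$ jumps. Thus the exponent $5/2$ reflects the noise in the initial configuration, which acts as a frozen force in the interface picture of \cite{VDMZ00}.

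\section{The Abelian Property on an interval}

\subsection{Stacks and least action}
We use the Diaconis--Fulton representation \cite{RS12,Rol20}, in which each site has an i.i.d.\ stack of jump and sleep instructions. It is convenient to index a stack by its jumps. Let $L_x(j)$ and $R_x(j)$ be the numbers of left and right jumps among the first $j$ jump instructions at $x$. For $j\ge0$, let the \emph{mark} $b(x,j)$ be $1$ if a sleep instruction lies between the $j$th and the $(j+1)$st jump instruction, and $0$ otherwise. The directions are fair coins, the marks are $\mathrm{Ber}(\lambda/(1+\lambda))$, and all are independent.

Starting from active particles, a site that has made $j$ jumps must make another one exactly when it holds more than $b(x,j)$ particles. Such a jump is a \emph{legal} toppling. An \emph{odometer} records the number of jumps at each site. If $u$ is the odometer of the stabilization on the cycle, then a Chernoff bound on the number of sleep instructions gives, for every $\delta>0$,
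\begin{equation}\label{e:T}
\sum_xu(x)\le T_n\le C\sum_xu(x)+n^{1+\delta}\qquad\text{w.o.p.}
\end{equation}

Consider $[1,m]$ with a sink beyond each end and a configuration $\eta$. We add $\alpha$ particles at $1$ and $\beta$ particles at $m$, and call $(\alpha,\beta)$ the \emph{inputs}. An odometer $v$ has \emph{crossing numbers} $l_x=L_x(v(x))$ and $r_x=R_x(v(x))$, and we put $r_0=\alpha$ and $l_{m+1}=\beta$. It leaves
\begin{equation}\label{e:balance}
\xi(x)=\eta(x)+r_{x-1}+l_{x+1}-l_x-r_x
\end{equation}
particles at $x$. We call $v$ \emph{stable} if $\xi(x)\le b(x,v(x))$ for all $x$; negative values of $\xi$ are allowed. The same definition, without inputs, applies on the cycle. The odometer of a legal stabilization is the \emph{true odometer}. Its \emph{outputs} are $X^-=l_1$ and $X^+=r_m$, and it \emph{retains} $\sum_x\xi(x)$ particles.

\begin{lemma}\label{l:lap}
The odometer of a legal sequence is at most any stable odometer, so the true odometer is the least stable one. Moreover:
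\begin{enumerate}[(i)]
\item \emph{(Monotonicity)} The true odometer is nondecreasing in $\eta,\alpha,\beta$ and nonincreasing in the marks.
\item \emph{(Restriction)} Its restriction to a subinterval is the true odometer of that subinterval, with the actual incoming crossing numbers as inputs.
\item \emph{(Gluing)} Cut an interval or the cycle into subintervals, and assign a number to each direction of each cut edge. Suppose that every piece, with the assigned numbers as inputs, has outputs at most the assigned numbers. Then the true odometer is at most the concatenation of the true odometers of the pieces.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose a legal sequence first exceeds a stable $v$ at $x$. Just before this, $x$ has made $v(x)$ jumps and has received no more particles than under $v$. It therefore holds at most $b(x,v(x))$ particles, and the toppling is not legal. This proves the first claim, and (i) follows. The concatenation in (iii) is stable. In (ii) the restriction is stable for the subinterval. Replacing it by the true odometer of the subinterval preserves stability everywhere, so the two agree by minimality.
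\end{proof}

\subsection{Walking particles out}
To \emph{walk out} a collection of particles in $[1,m]$, we move them one at a time along the unused jump instructions until they reach a sink, ignoring the marks. Their paths are independent simple random walks. Let $w$ be the resulting odometer. The \emph{shifted stacks}, obtained by deleting the first $w(x)$ directions and marks at each $x$, have the original law and are independent of the paths. In the next lemma inputs are regarded as part of the configuration.

\begin{lemma}\label{l:walk}
Let $\eta=\eta'+\eta''$ have true odometer $u$. Walk out $\eta''$, with odometer $w$, and let $v$ be the true odometer of $\eta'$ in the shifted stacks. Then $u\le w+v$. Equality holds if $u\ge w$, and in particular if $\eta'\ge1$ everywhere.
\end{lemma}

\begin{proof}
An odometer $v'$ is stable for $\eta'$ in the shifted stacks if and only if $w+v'$ is stable for $\eta$. This gives $u\le w+v$, and also $v\le u-w$ when $u\ge w$. If $\eta'\ge1$, every step of the walkers is made from a site with at least two particles. These steps are legal, so $u\ge w$.
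\end{proof}

Write $\mathbf 1$ for the configuration with one particle at each site. Its stabilization has law $\pi_m$ \cite{LL24}. Lemma \ref{l:walk} has two consequences, which also appear in \cite{LL24,For25}.
\begin{enumerate}
\item[(S1)] If $\eta\ge\mathbf 1$, then for all inputs the final configuration has law $\pi_m$.
\item[(S2)] For all $\eta$ and all inputs, the number of particles retained is stochastically at most $N_m$.
\end{enumerate}
For (S2), walk out $(\eta\vee\mathbf 1)-\eta$ and use (S1). We shall also use the following known results.

\begin{theorem}[\cite{HJJ24}, {\cite[Proposition 1]{For25}}]\label{t:known}
We have $\E N_m/m\to\mu_c$. For $\mu>\mu_c$, the probability $\P(N_m\ge\mu m)$ decays exponentially in $m$. The variable $N_{m+m'+1}$ stochastically dominates the sum of independent copies of $N_m$ and $N_{m'}$. In particular $\E N_m\le\mu_c(m+1)$ for all $m$.
\end{theorem}

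\subsection{Crossing numbers}
For $k,y\in[1,m]$ put
\[
d(k)=\min(k,m+1-k),\qquad h(k)=\alpha+\frac{(\beta-\alpha)k}{m+1},\qquad
\Gamma(k,y)=\frac{\min(k,y)\,(m+1-\max(k,y))}{m+1}.
\]
The Green function of simple random walk on $[1,m]$ is $2\Gamma$. By summation by parts, if all the partial sums $\sum_{y\le j}f(y)$ are at most $D$ in absolute value, then
\begin{equation}\label{e:abel}
\Big|\sum_y\Gamma(k,y)f(y)\Big|\le2d(k)D.
\end{equation}

\begin{lemma}\label{l:formula}
For any odometer on $[1,m]$, let $M_k=\sum_{x=1}^k(r_x-l_x)$. Then for $k\in[1,m]$,
\begin{equation}\label{e:formula}
l_k=h(k)+\sum_y\Gamma(k,y)\big(\eta(y)-\xi(y)\big)+M_{k-1}-\frac{k}{m+1}M_m .
\end{equation}
The mirror image of this identity holds for $r_k$.
\end{lemma}

\begin{proof}
Let $s_x=l_{x+1}-r_x$. By \eqref{e:balance}, $s_x-s_{x-1}=\xi(x)-\eta(x)$. Also $l_1=\alpha+s_0$ and $l_{x+1}-l_x=s_x+(r_x-l_x)$. Hence for $1\le k\le m+1$,
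\[
l_k=\alpha+ks_0+\sum_{y<k}(k-y)(\xi(y)-\eta(y))+M_{k-1}.
\]
Use the case $k=m+1$, where $l_{m+1}=\beta$, to eliminate $s_0$.
\end{proof}

\begin{lemma}\label{l:rw}
Let $v$ be the true odometer, or the odometer obtained by walking out some of the particles. Write $|\eta|=\sum_y\eta(y)$. For $z,t\ge1$, $x\in[1,m]$ and $S\subset[1,m]$,
\begin{align}
&\P\big(v(x)>4h(x)+4d(x)(|\eta|+z)\big)\le e^{-z},\label{e:size}\\
&\P\Big(\Big|\sum_{y\in S}(r_y-l_y)\Big|>z\sqrt t,\ \sum_{y\in S}v(y)\le t\Big)\le2e^{-z^2/2}.\label{e:noise}
\end{align}
\end{lemma}

\begin{proof}
Walking out all the particles gives a stable odometer $w\ge v$, with $\E w(x)\le2h(x)+2d(x)|\eta|$. Let $V$ be the number of visits to $x$ of one walker. Given $V>0$, it is geometric with mean at most $2d(x)$. Hence $\E e^{\theta V}\le1+2\theta\,\E V$ for $\theta=1/(4d(x))$, and Markov's inequality gives \eqref{e:size}. The directions used at sites of $S$, read in the order in which they are used, are fair coins. So \eqref{e:noise} is the maximal form of Hoeffding's inequality.
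\end{proof}

\section{Fluctuations of the stationary state}

This section proves Theorem \ref{t:fluct}. The configuration $\eta$ is $\mathbf 1$ throughout, so (S1) applies to every subinterval and every deterministic choice of inputs. For $\xi\sim\pi_m$ let
\[
U_m=\sum_y\Gamma(1,y)\xi(y)=\sum_y\Big(1-\frac y{m+1}\Big)\xi(y).
\]
Call $a$ \emph{admissible} if $|U_m-\E U_m|\le m^a$ w.o.p. Clearly $1$ is admissible.

\begin{proposition}\label{p:step}
If $a\in(1/2,1]$ is admissible and $0<\e<1/2$, then every
\[
a'>\max\{a-\e(a-\tfrac12),\ \tfrac12+\e\}
\]
is admissible.
\end{proposition}

We deduce the theorem first.

\begin{proof}[Proof of Theorem \ref{t:fluct}]
Let $a_*$ be the infimum of the admissible exponents. If $a_*>1/2$, then Proposition \ref{p:step}, with $\e<a_*-1/2$ and $a$ close to $a_*$, gives a smaller admissible exponent. So every $a>1/2$ is admissible. Now $N_m$ is the sum of $U_m$ and its mirror image, which has the same law. Therefore $|N_m-\E N_m|\le m^a$ w.o.p.\ for every $a\in(1/2,1)$.

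Stabilize $\mathbf 1$ on $[1,2k]$. By \eqref{e:size}, the crossing numbers at the middle edge are at most $Ck^2$ w.o.p. By (S1) and a union bound over the inputs, w.o.p.\ each half retains $\E N_k$ particles up to an error $k^a$, for all inputs of this size at once. Restriction then gives $|\E N_{2k}-2\E N_k|\le3k^a$ for large $k$. Applying this to $k,2k,4k,\dots$ and using Theorem \ref{t:known}, we get $|\E N_k-\mu_ck|\le Ck^a$.

Finally, stabilize $\mathbf 1$ on $[1,m]$ to obtain $\xi\sim\pi_m$. For $\sqrt m\le k\le m$, the same union bound, now over inputs of size at most $Cm^2$, shows that $|\sum_{y\le k}\xi(y)-\mu_ck|\le Ck^a$ w.o.p. The case $k<\sqrt m$ is trivial.
\end{proof}

\subsection{Regular blocks}
We turn to Proposition \ref{p:step} and prove the required bound for $U_n$. We may assume $a'<1$. Choose $a_1$ and $\delta>0$ with
\[
a_1>\max\{(1-\e)a,\ \tfrac12+\tfrac\e2+\delta\}\qquad\text{and}\qquad a_1+\tfrac\e2+\delta<a',
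\]
and put $\kappa=\lceil n^{a_1}\rceil$ and $m=\lfloor n^{1-\e}\rfloor$. Divide $[1,n]$ into $J\le2n^\e$ blocks with lengths in $[m,2m]$.

Call a block of length $k$ \emph{regular} if, for all inputs $\alpha,\beta\in[0,20n^2]$, its outputs satisfy
\begin{equation}\label{e:regular}
\Big|X^--\alpha-\frac{\beta-\alpha}{k+1}-c_k\Big|\le\kappa,\qquad
\Big|X^+-\beta+\frac{\beta-\alpha}{k+1}-c_k\Big|\le\kappa,
\end{equation}
where $c_k=k/2-\E U_k$. Each block is regular w.o.p. Indeed, fix the inputs and apply \eqref{e:formula} at the first site. The error is $\E U_k-U_k-M_k/(k+1)$. Its first part is at most $k^a$ w.o.p. The block makes at most $Cmn^2$ jumps w.o.p.\ by \eqref{e:size}, so the second part is at most $Cn^{1+\delta}m^{-1/2}$ w.o.p.\ by \eqref{e:noise}. Both are $o(\kappa)$. The right output is handled symmetrically, and there are polynomially many inputs.

On the whole interval $[1,n]$ we use the left input $\alpha_0=2n^2$ and a right input $\beta\in[n^2,3n^2]$. Write $X^-(\beta)$ for the left output. W.o.p., for all such $\beta$,
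\begin{equation}\label{e:range}
\text{all crossing numbers lie in }[n^2/2,\,20n^2].
\end{equation}
The upper bound is \eqref{e:size}. The lower bound follows from \eqref{e:formula}, since $h\ge n^2$, $\mathbf 1-\xi\ge0$, and the terms involving $M$ are $o(n^2)$ by \eqref{e:noise}.

For a threshold $t$, define
\[
\Phi=\max\{\beta\in[n^2,3n^2]\cap\Z:\ X^-(\beta)\le t\},
\]
with $\Phi=n^2$ if there is no such $\beta$. Let $\cF_j$ be generated by the stacks in the first $j$ blocks.

\subsection{Resampling a block}

\begin{lemma}\label{l:incr}
Uniformly in $t$ and $j$, we have $\big|\E[\Phi\mid\cF_j]-\E[\Phi\mid\cF_{j-1}]\big|\le6\kappa n$ w.o.p.
\end{lemma}

\begin{proof}
Write the stacks as $(P,\omega,F)$, where $\omega$ belongs to block $j$, $P$ to the sites on its left, and $F$ to the $f\ge0$ sites on its right. Let $\tilde\omega$ be an independent copy of $\omega$. With $k$ the length of the block, set
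\[
\gamma=2\kappa(k+1),\qquad\gamma'=\gamma-4\kappa .
\]
Note that $0\le\gamma'\le\gamma=o(n^2)$.

In the interval carrying $F$, walk out $\gamma'$ particles from the left end. Then walk out particles from the right end, one at a time, until exactly $\gamma$ particles in total have exited on the left. Let $Z$ be the number of particles started at the right end, and let $\tilde F$ be the shifted stacks. If $f=0$, put $Z=\gamma$. Then $\tilde F$ has the law of $F$, and $(\tilde F,Z)$ is independent of $(P,\omega,\tilde\omega)$. By the gambler's ruin formula,
\[
\E Z=(f+1)\Big(\gamma-\frac{\gamma'f}{f+1}\Big)=\gamma+4\kappa f\le5\kappa n .
\]
When $f\ge1$, Lemma \ref{l:walk} shows that for $r'\ge\gamma'$ and $\beta\ge Z$ the left outputs of this interval satisfy
\begin{equation}\label{e:shift}
X^-_F(r',\beta)=\gamma+X^-_{\tilde F}(r'-\gamma',\beta-Z).
\end{equation}

Let $G$ be the event that $\omega$ and $\tilde\omega$ are regular and that \eqref{e:range} holds for $(P,\omega,F)$. We claim that on $G$,
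\begin{equation}\label{e:compare}
\Phi(P,\omega,F)\le\Phi(P,\tilde\omega,\tilde F)+Z.
\end{equation}
Let $\beta=\Phi(P,\omega,F)$. We may assume $\beta-Z>n^2$, since otherwise there is nothing to prove. Stabilize $(P,\omega,F)$ with inputs $(\alpha_0,\beta)$; the left output is at most $t$. Let $r,l$ be the numbers of rightward and leftward crossings of the edge just left of block $j$, and let $r',l'$ be those of the edge just right of it. By restriction, $\omega$ has outputs $(l,r')$ for the inputs $(r,l')$.

Give $\tilde\omega$ the inputs $(r,l'-\gamma)$, and compare \eqref{e:regular} for the two blocks. The left output of $\tilde\omega$ is at most
\[
l+2\kappa-\frac{\gamma}{k+1}=l,
\]
and its right output is at most
\[
r'+2\kappa-\gamma+\frac\gamma{k+1}=r'-\gamma'.
\]
By \eqref{e:shift}, the interval carrying $\tilde F$ has left output $l'-\gamma$ for the inputs $(r'-\gamma',\beta-Z)$. If $f=0$, we have instead $l'-\gamma=\beta-Z$ directly. The piece $P$ keeps its inputs $(\alpha_0,l)$. By gluing, $(P,\tilde\omega,\tilde F)$ with inputs $(\alpha_0,\beta-Z)$ has left output at most $t$. This proves \eqref{e:compare}.

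Off $G$, the two values of $\Phi$ differ by at most $2n^2$. Taking expectations given $(P,\omega)$ yields
\[
\E[\Phi\mid\cF_j]-\E[\Phi\mid\cF_{j-1}]\le5\kappa n+2n^2\,\P(G^c\mid P,\omega).
\]
Taking expectations given $(P,\tilde\omega)$ yields the corresponding lower bound, with $\tilde\omega$ in the role of $\omega$. Since $G$ holds w.o.p., Markov's inequality shows that both conditional probabilities of $G^c$ are at most $n^{-2}$ w.o.p.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:step}]
Let $\Delta=\lceil n^{a_1+\e/2+\delta}\rceil$. Truncate the $J$ martingale increments at $6\kappa n$ and recentre them. The increments never exceed $2n^2$, so by Lemma \ref{l:incr} this changes their sum by at most $1$ w.o.p. Azuma's inequality gives
\begin{equation}\label{e:Phi}
|\Phi-\E\Phi|\le n\Delta\qquad\text{w.o.p., uniformly in }t.
\end{equation}

Let $\nu$ be a median of $U_n$, and choose $t=\alpha_0+n/2-\nu$. For $|i|\le4$ let $\beta_i=\alpha_0+i(n+1)\Delta$. These lie in $(n^2,3n^2)$, since $\Delta=o(n)$. By \eqref{e:formula} and Lemma \ref{l:rw},
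\begin{equation}\label{e:XU}
\big|X^-(\beta_i)-t-i\Delta+(U^{(i)}-\nu)\big|\le\Delta/2\qquad\text{w.o.p.},
\end{equation}
where each $U^{(i)}$ has the law of $U_n$ by (S1). Hence each of the events $X^-(\beta_{-1})\le t$ and $X^-(\beta_1)>t$ has probability at least $1/3$. As $X^-$ is monotone, the same holds for $\Phi\ge\beta_{-1}$ and for $\Phi<\beta_1$.

By \eqref{e:Phi} we conclude that $\beta_{-3}\le\Phi\le\beta_3$ w.o.p. Thus $X^-(\beta_{-3})\le t<X^-(\beta_4)$ w.o.p., and \eqref{e:XU} gives $|U_n-\nu|\le5\Delta$ w.o.p. Since $0\le U_n\le n$ and $\Delta=o(n^{a'})$, the exponent $a'$ is admissible.
\end{proof}

\section{Polynomial fixation at the critical density}

We now prove Theorems \ref{t:crit} and \ref{t:window}. Three lemmas are needed; we state them here and prove them after the theorems.

The first one extends (S1) to configurations with empty sites. It says how large the inputs must be for the initial configuration to be forgotten.

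\begin{lemma}\label{l:free}
Fix $\delta\in(0,1/2)$. Let $\eta$ be a configuration on $[1,m]$, and suppose that
\[
\max\{\disc(\eta),m^{1/2+\delta}\}\le D\le2m\qquad\text{and}\qquad10mD\le\alpha+\beta\le100m^2 .
\]
The stabilization can be coupled with $\xi\sim\pi_m$ so that the following hold w.o.p.
\begin{enumerate}[(a)]
\item The final configuration is $\xi$.
\item For all $k\in[1,m]$, both $l_k$ and $r_k$ lie in $[h(k)/2,\,2h(k)]$.
\item $\big|X^--h(1)-\sum_y\Gamma(1,y)(\eta(y)-\mu_c)\big|\le m^{1/2+\delta}$, and the mirror image holds for $X^+$.
\end{enumerate}
The same is true if all the initial marks $b(x,0)$ are replaced by $0$.
\end{lemma}

For the second lemma, identify the cycle minus the site $0$ with $[1,m]$, where $m=n-1$.

\begin{lemma}\label{l:rounds}
Fix $\delta\in(0,1/2)$. Start the cycle from $K$ active particles whose restriction to $[1,m]$ has discrepancy at most $D$, where $m^{1/2+\delta}\le D\le2m$. If $q=\P(N_m\ge K)$ is at least $n^{-15}$, then $T_n\le n^{2+2\delta}D/q$ w.o.p.
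\end{lemma}

The third lemma bounds $q$ from below. Theorem \ref{t:fluct} does not suffice for this, because its error term is larger than the deficits considered here.

\begin{lemma}\label{l:tail}
Fix $\e\in(0,1/50]$. For all large $m$,
\begin{enumerate}[(i)]
\item $\P\big(N_m\ge\lfloor\mu_c(m+1)\rfloor\big)\ge m^{-15}$;
\item $\P\big(N_m\ge\mu_cm-m^{1/2-\e}\big)\ge m^{-31\e}$.
\end{enumerate}
\end{lemma}

We also record a bound in the opposite direction. Let $H$ be the total number of jumps out of $0$ on the cycle. Let $N(j)$ be the number of particles that $[1,m]$ retains with the inputs $(R_0(j),L_0(j))$. Then
\begin{equation}\label{e:H}
H=\min\{j\ge0:\ K-N(j)\le b(0,j)\}.
\end{equation}
Indeed, $H$ satisfies the inequality by restriction, and any $j$ that satisfies it gives a stable odometer on the cycle. For fixed $j$ the inputs are independent of the stacks in $[1,m]$. So (S2) and a union bound give
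\begin{equation}\label{e:lower}
\P(H\le t)\le(t+1)\,\P(N_m\ge K-1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{t:window}]
For (i), apply Lemma \ref{l:rounds} with $D=2m$ and $\delta=1/4$, using Lemma \ref{l:tail}(i). For (ii), Theorem \ref{t:fluct} shows that $N_m<K-1$ w.o.p. Now use \eqref{e:lower} and $T_n\ge H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:crit}]
It suffices to prove both bounds for small $\e$, with a fixed multiple of $\e$ in the exponent.

\emph{Upper bound.} By Hoeffding's inequality, the initial discrepancy is at most $D=m^{1/2+\e}$ w.o.p. If in addition $K\le\mu_cm-m^{1/2-\e}$, then Lemma \ref{l:rounds} with $\delta=\e$ and Lemma \ref{l:tail}(ii) give $T_n\le n^{5/2+34\e}$ w.o.p. The event $\mu_cm-m^{1/2-\e}<K\le\mu_cn$ has probability $O(n^{-\e})$, while $\P^{\mu_c}(K\le\mu_cn)\to1/2$.

\emph{Lower bound.} Now let $m=\lfloor n^{1-\e}\rfloor$ and $\delta=\e/4$. Stabilize a $\mathrm{Ber}(\mu_c)$ configuration $\eta$ on $[1,m]$ with zero inputs. By (S2) and Theorem \ref{t:known}, the expected number of particles retained, given $\eta$, is at most $\mu_c(m+1)$. By symmetry and the central limit theorem, there is $c_1>0$ such that
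\begin{equation}\label{e:exits}
\E X^-\ge\tfrac12\,\E\big(|\eta|-\mu_c(m+1)\big)_+\ge2c_1\sqrt m .
\end{equation}

For $\sqrt m\le k\le m$ let $\beta_k=\lceil10k^{3/2+\delta}\rceil$. The restriction of $\eta$ to $[1,k]$ has discrepancy at most $k^{1/2+\delta}$ w.o.p. By Lemma \ref{l:free}(c) and \eqref{e:abel}, w.o.p.\ the left output of $[1,k]$ with inputs $(0,\beta_k)$ satisfies
\begin{equation}\label{e:barrier}
X^-_{[1,k]}(0,\beta_k)\le14k^{1/2+\delta}\qquad\text{for all such }k.
\end{equation}
Taking $k=m$ and using monotonicity, we get $X^-\le14m^{1/2+\delta}$ w.o.p. Also $X^-\le m$ always. With \eqref{e:exits}, this shows that the event that $X^-\ge c_1\sqrt m$ and \eqref{e:barrier} holds has probability at least $m^{-2\delta}$.

Work on this event, and let $k_0=\lceil m^{1-\e}\rceil$. For $k\in[k_0,2k_0]$ we have $14k^{1/2+\delta}<c_1\sqrt m$. By restriction and monotonicity, this forces $l_{k+1}>\beta_k$. Summing over $k$, the interval makes at least $k_0^{5/2}\ge n^{5/2-5\e}$ jumps.

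The cycle contains at least $n^\e/2$ disjoint intervals of length $m$. Their stabilizations with zero inputs are independent, and each has odometer at most that of the cycle. Hence
\[
\P^{\mu_c}(T_n<n^{5/2-5\e})\le(1-m^{-2\delta})^{n^\e/2}\le\exp(-n^{\e/2}/2).\qedhere
\]
\end{proof}

\subsection{Forgetting the initial configuration}

\begin{proof}[Proof of Lemma \ref{l:free}]
Let $u$ be the true odometer of $\eta^+=\eta\vee\mathbf 1$ with inputs $(\alpha,\beta)$. Its final configuration $\xi$ has law $\pi_m$. Using the same stacks, let $w$ be the odometer obtained by walking out $\eta^+-\eta$. We stabilize $\eta$ with the shifted stacks, and show that w.o.p.\ its true odometer is $u-w$.

Subtracting \eqref{e:formula} for $w$ from \eqref{e:formula} for $u$ gives
\begin{equation}\label{e:diff}
L_k(u(k))-L_k(w(k))=h(k)+\sum_y\Gamma(k,y)(\eta(y)-\xi(y))+\Xi_k^u-\Xi_k^w,
\end{equation}
where $\Xi_k=M_{k-1}-kM_m/(m+1)$. Note that
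\[
h(k)\ge\frac{(\alpha+\beta)d(k)}{m+1}\ge9d(k)D .
\]
By Theorem \ref{t:fluct}, $\disc(\xi)\le m^{1/2+\delta/2}\le D$ w.o.p. So by \eqref{e:abel}, the sum in \eqref{e:diff} is at most $4d(k)D\le\frac49h(k)$ in absolute value.

Next we bound $\Xi_k$ for either odometer. Since $|\eta^+|\le4m$, \eqref{e:size} shows that w.o.p.\ both odometers are at most $C(h(x)+md(x))$ at every $x$. In particular each makes at most $Cm^3$ jumps. If $k\le(m+1)/2$, then $h(x)\le2h(k)$ for $x\le k$. Hence \eqref{e:noise} gives, w.o.p.,
\[
|\Xi_k|\le Cm^{\delta/4}\Big(\sqrt{d(k)h(k)}+d(k)\sqrt m\Big).
\]
For larger $k$ the same bound follows from
\[
\Xi_k=\frac{m+1-k}{m+1}M_m-\sum_{x\ge k}(r_x-l_x).
\]
The bound is $o(h(k))$, because $h(k)/d(k)\ge9m^{1/2+\delta}$.

Thus the left side of \eqref{e:diff} lies in $[h(k)/2,2h(k)]$ for all $k$, and so does its analogue for right jumps. In particular $u>w$ everywhere. By Lemma \ref{l:walk}, $u-w$ is the true odometer of $\eta$ in the shifted stacks. This proves (a) and (b). For (c), take $k=1$ in \eqref{e:diff}. Then $|\Xi_1|=|M_m|/(m+1)\le Cm^{1/2+\delta/4}$, and by \eqref{e:abel}, replacing $\xi$ by $\mu_c$ costs at most $2m^{1/2+\delta/2}$.

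Finally, setting the initial marks of the shifted stacks to $0$ can only increase the true odometer. Being strictly positive, $u-w$ remains stable, so the true odometer does not change.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:rounds}]
We build a stable odometer on the cycle in rounds. In each round we first execute the next $t=\lceil10mD\rceil$ jumps at $0$, allowing the count there to become negative. Then we stabilize $[1,m]$, treating the marks at the current positions of its stacks as $0$. Particles that leave $[1,m]$ return to $0$.

All the other marks and directions used in a round have not been inspected before, and the inputs satisfy $\alpha+\beta=t$. So if the round begins with discrepancy at most $D$, Lemma \ref{l:free} applies conditionally on the past. W.o.p.\ the round uses at most $5nt$ jumps and ends in a sample from $\pi_m$. By Theorem \ref{t:fluct}, w.o.p.\ this sample again has discrepancy at most $D$.

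Call a round successful if it leaves at least $K$ particles in $[1,m]$. The count at $0$ is then nonpositive, so the accumulated odometer is stable on the cycle and bounds the true one. A round that begins with discrepancy at most $D$ succeeds with conditional probability at least $q/2$. Hence w.o.p.\ one of the first $\lceil n^\delta/q\rceil$ rounds succeeds, and the true odometer has sum at most $Cn^{2+\delta}D/q$. Now use \eqref{e:T}.
\end{proof}

\subsection{Reaching the critical density}

\begin{proof}[Proof of Lemma \ref{l:tail}(i)]
Stabilize $\mathbf 1$ on an interval of length $m^3$, divided into $m^2$ blocks of length $m$. By Theorem \ref{t:fluct} and \eqref{e:size}, w.o.p.\ it retains at least $\mu_cm^3-m^{9/5}$ particles and all its crossing numbers are at most $5m^6$. Some block then retains at least $\mu_cm-m^{-1/5}$ particles. This count is an integer and $\mu_c<1$, so for large $m$ it is at least $\lfloor\mu_c(m+1)\rfloor$.

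There are at most $36m^{14}$ choices of a block and its two inputs. For each fixed choice, the number retained has the law of $N_m$ by (S1). The claim follows from restriction and a union bound.
\end{proof}

For part (ii) we use fewer blocks and round the inputs to a coarse grid.

\begin{proof}[Proof of Lemma \ref{l:tail}(ii)]
Set
\[
\delta=\e/10,\quad J=\lceil m^{4\e}\rceil,\quad A=\lceil10(Jm)^{3/2+\delta}\rceil,\quad
\ell=\lfloor m^{1-4\e}\rfloor,\quad\Delta=\lfloor\ell^{3/2}\rfloor .
\]
For large $m$ we have $\Delta\le A/6$, $A\le\ell^2$ and $2A/\Delta+1\le m^{13\e}$.

Take the configuration $\eta(y)=\lfloor\mu_cy\rfloor-\lfloor\mu_c(y-1)\rfloor$ on $[1,Jm]$. It has discrepancy at most $1$ on every subinterval. Thus Lemma \ref{l:free} applies to every subinterval of length $m$ or $\ell$ with inputs in $[A/3,2A]$, and to the whole interval with inputs $(A,A)$. We may assume that (c) holds simultaneously for all these subintervals and inputs, since this is so w.o.p.

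Stabilize $[1,Jm]$ with inputs $(A,A)$, and divide it into $J$ blocks of length $m$. By Lemma \ref{l:free} and Theorem \ref{t:fluct}, w.o.p.\ all crossing numbers lie in $[A/2,2A]$, and some block $B$ retains at least
\begin{equation}\label{e:goodblock}
\mu_cm-(Jm)^{1/2+\delta}/J\ \ge\ \mu_cm-m^{1/2-3\e/2}
\end{equation}
particles. Let $(\alpha,\beta)$ be the actual inputs of $B$. Round them down to multiples $(\alpha',\beta')$ of $\Delta$.

We show that rounding loses few particles. Let $B'$ consist of the first $\ell$ sites of $B$, and let $l$ be the actual number of crossings into $B'$ from the right. By restriction and monotonicity,
\[
X^-_B(\alpha,\beta)=X^-_{B'}(\alpha,l)\qquad\text{and}\qquad X^-_B(\alpha',\beta')\le X^-_{B'}(\alpha',l).
\]
Applying (c) twice in $B'$, we obtain
\[
X^-_B(\alpha',\beta')-\alpha'\ \le\ X^-_B(\alpha,\beta)-\alpha+\frac{\Delta}{\ell+1}+2\ell^{1/2+\delta}.
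\]
So the net loss of particles through the left end of $B$ grows by at most $3\ell^{1/2+\delta}$. The same holds at the right end. Since $\ell^{1/2+\delta}\le m^{1/2-3\e/2}$, it follows from \eqref{e:goodblock} that $B$ retains at least $\mu_cm-m^{1/2-\e}$ particles with the inputs $(\alpha',\beta')$.

There are at most $Jm^{26\e}\le2m^{30\e}$ possible triples $(B,\alpha',\beta')$. For each fixed triple, Lemma \ref{l:free}(a) shows that the law of the number retained is within $e^{-m^c}$ of that of $N_m$ in total variation. A union bound completes the proof.
\end{proof}

\begin{remark}\label{r:open}
By \eqref{e:lower} and Lemma \ref{l:rounds}, whether $T_n$ is polynomial for $K-\mu_cn$ of order $+\sqrt n$ is a question about the upper tail of $N_m$ at that scale. Levine and Silvestri \cite{LS24} conjecture that $\pi_m$ is hyperuniform. If Theorem \ref{t:fluct} holds with some exponent below $1/2$, then \eqref{e:lower} makes $T_n$ stretched exponential with high probability under $\P^{\mu_c}(\,\cdot\mid K>\mu_cn)$. We therefore expect that the conditioning in Theorem \ref{t:crit} cannot be removed, but we do not prove this.
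\end{remark}

\section{Fixation away from the critical density}

It remains to prove Theorem \ref{t:off}.

\subsection{Fast fixation}

\begin{proof}[Proof of Theorem \ref{t:off}(i)]
We may assume $\e<1$. Let $m=\lceil n^{\e/3}\rceil$ and cut the cycle into blocks with lengths in $[m,2m]$. Assign the number $A=20m^2$ to both directions of every cut edge. Lemma \ref{l:free} applies to a block of length $k$ with $D=k$, $\delta=1/4$ and inputs $(A,A)$. By (c) and Hoeffding's inequality, w.o.p.\ both outputs are at most
\[
A-(\mu_c-\mu)k/2+2k^{3/4}\le A .
\]
By (b), w.o.p.\ the odometer of the block is at most $4A$. By gluing, the true odometer of the cycle is at most $4A$ everywhere w.o.p., and \eqref{e:T} gives the result.
\end{proof}

\subsection{Slow fixation}
Let $m=n-1$ again, and let $\xi_j$ be the configuration on $[1,m]$ after stabilization with the inputs $(R_0(j),L_0(j))$. Then $(\xi_j)$ is the driven-dissipative chain, with each particle added at a uniformly chosen end. The following mixing estimate is a crude form of one in \cite{LL24}.

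\begin{lemma}\label{l:mix}
For large $n$ and any starting state, the law of $(\xi_j)$ after $n^5$ steps is within $2^{-n^2}$ of $\pi_m$ in total variation.
\end{lemma}

\begin{proof}
Add $n^3$ particles, and at first topple only sites holding at least two particles. Each added particle then follows a random walk until it finds an empty site or exits. If never stopped, such a walk would exit at the opposite end with probability $1/n$. With probability at least $1/2$, at least $n$ of the walks have this property. At most $n-1$ of these can be stopped by an empty site, so one of them crosses the whole interval.

In that case every site ends this phase with one particle and an uninspected current mark. Completing the stabilization gives a sample from $\pi_m$. Thus the $n^3$-step transition kernel dominates $\pi_m/2$, and the lemma follows by iteration.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:off}(ii)]
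\emph{The rate.} Put $g(n,k)=-\log\P(N_{n-1}\ge k)$. By Theorem \ref{t:known},
\[
g(n+n',k+k')\le g(n,k)+g(n',k').
\]
Also $\P(N_m=m)\ge(\lambda/(1+\lambda))^m$. So for $\mu\in(0,1)$, the ratio $g(n,\mu n)/n$ converges to a finite limit. This limit is nondecreasing and midpoint convex in $\mu$, hence continuous. It therefore equals $I(\mu)$, and it is positive for $\mu>\mu_c$ by Theorem \ref{t:known}. If $K/n\to\mu$, then both $\P(N_m\ge K)$ and $\P(N_m\ge K-1)$ equal $e^{-(I(\mu)+o(1))n}$.

\emph{The law of $H$.} By \eqref{e:H}, $H$ is the hitting time of a set $S$ by the Markov chain $(\xi_j,b(0,j))$. The stationary probability $q$ of $S$ lies between the two probabilities above. Let $\tau=n^5$ and $s=\lceil q^{-1/2}\rceil$. Let $\rho$ be the probability that the stationary chain visits $S$ during $s$ consecutive steps. A union bound gives $\rho\le sq\to0$. Inspecting the chain every $\tau$ steps and using Lemma \ref{l:mix} gives $\rho\ge sq/(2\tau)$.

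Divide time into alternating pauses of length $\tau$ and trials of length $s$, beginning with a pause. By Lemma \ref{l:mix}, each trial visits $S$ with probability $\rho+O(2^{-n^2})$, conditionally on the earlier trials. So $\rho$ times the index of the first such trial converges in law to an exponential variable of mean one.

The first pause visits $S$ with probability $o(1)$, by \eqref{e:lower}. Each later pause does so with probability at most $\tau q+2^{-n^2}=o(\rho)$. The pauses can thus be neglected, and $\rho H/s$ has the same exponential limit. Note that $1/q\le s/\rho\le2\tau/q$.

\emph{From $H$ to $T_n$.} Fix $j\ge n^{20}$ and consider $[1,m]$ with the inputs $(R_0(j),L_0(j))$. Apply Lemma \ref{l:rw} with $z=j^{1/10}$. Outside an event of probability $Cne^{-z}$, both inputs equal $j/2+O(z\sqrt j)$, the interval makes at most $5nj$ jumps, and the terms involving $M$ in \eqref{e:formula} are $O(z\sqrt{nj})$. The sum over $y$ in \eqref{e:formula} is $O(n^2)$. So every site makes $j(1+O(j^{-1/3}))$ jumps.

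The failure probabilities, summed over $j\ge n^{20}$, are $o(1)$. Since $H\ge n^{20}$ with high probability, the estimate applies to $j=H$. Each jump takes $1+\lambda$ instructions on average. By Chernoff bounds for the stacks, $T_n/(nH)\to1+\lambda$ in probability. The theorem follows with $t_n=(1+\lambda)ns/\rho$.
\end{proof}

\end{document}
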